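\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem*{assumption}{Assumption}
\newtheorem{remark}{Remark}

\renewcommand{\labelenumi}{\textup{(\roman{enumi})}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\dX}{\dot X_1}
\newcommand{\hB}{\widehat B}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\e}{\mathrm{e}}
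\newcommand{\llangle}{\langle\mkern-4mu\langle}
\newcommand{\rrangle}{\rangle\mkern-4mu\rangle}
\numberwithin{equation}{section}

\begin{document}

\title{Finite conductivity for the Anderson model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the Anderson model on $\ZZ^d$ at arbitrary disorder and Fermi
energy. For every bounded single-site density with compact support, the
conductivity measure has no atoms, so the Drude weight vanishes. If the
density has bounded variation, as the uniform density does, the Kubo
conductivity is bounded uniformly in the energy. It follows that the mean
square displacement grows at most linearly in time, and that the conductivity
measure converges in total variation as $T\downarrow0$, at rate $\sqrt T$,
for every Fermi energy.
\end{abstract}

\maketitle

\section{Introduction}

The in-phase linear response of the Anderson model at temperature $T$ and
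chemical potential $\mu$ is described by a finite measure $\Sigma_\mu^T$ in
the frequency. This conductivity measure was introduced in \cite{KLM} for
Fermi energies in the region of localization. Klein and M\"uller \cite{KM}
extended it to $T=0$ and all $\mu$, in the form
\begin{equation}\label{intro1}
  \Sigma_\mu^0=\psi(\mu)\boldsymbol\delta_0+\Gamma_\mu^0 .
\end{equation}
Their main theorem states that $\Sigma_\mu^T\to\Sigma_\mu^0$ weakly as
$T\downarrow0$ for almost every $\mu$. The Drude weight $\psi(\mu)$ is
positive inside the band of the free Laplacian and zero in the region of
localization. They left open whether it also vanishes where extended states
are expected, and noted that the conductivity is believed to be finite at all
Fermi energies \cite[Remark~6]{KM}.

We show that $\psi=0$ under the hypotheses of \cite{KM}. If in addition the
single-site density has bounded variation, we prove that the conductivity is
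finite and that the zero-temperature limit holds in norm:
\begin{equation}\label{intro2}
  \Sigma_\mu^T([-\nu,\nu])\le C\nu ,\qquad
  \|\Sigma_\mu^T-\Sigma_\mu^0\|\le C\sqrt T
\end{equation}
for \emph{all} $\mu\in\RR$, $T\ge0$ and $\nu>0$. The same estimate gives the
diffusive upper bound
\begin{equation}\label{intro3}
  \EE\sum_{x\in\ZZ^d}|x|^2\,|\langle\delta_x,\e^{-\ii tH}\delta_0\rangle|^2
  \le C|t|\qquad\text{for all $t\in\RR$}.
\end{equation}
There is no restriction on the dimension or on the strength of the disorder.

The closest earlier work is the preprint \cite{O2}, on pure point spectrum
for $d=2$ and uniformly distributed potentials. It contains the basic
mechanism used in our proof of \eqref{intro2}: a one-site comparison
inequality equivalent to Lemma~\ref{concave} below, a truncated Cauchy law,
and a hierarchy of rare resonant cells that are exchanged for absorbers. We
claim no novelty for these ideas. That work is two-dimensional, is carried
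out at fixed energy, and makes no dynamical assertion. What we add is a
resonant cell that works in every dimension $d\ge2$, and an interpolation in
the imaginary part of the energy that controls the Kubo formula itself,
uniformly in the energy. No statement of \cite{O2} is used.

\section{Definitions and Results}

Let $H=H_0+V$ on $\ell^2(\ZZ^d)$, where
$(H_0\phi)(x)=\sum_{y\sim x}\phi(y)$ is the sum over nearest neighbors. The
$V(x)$ are independent, with a common bounded density $\rho$ of compact
support. The almost sure spectrum is $\mathfrak S=\supp\rho+[-2d,2d]$.

We recall the notation of \cite{KM}. The measurable covariant operators with
$\EE\|A\delta_0\|^2<\infty$ form a Hilbert space $\cK_2$ with inner product
$\llangle A,A'\rrangle=\EE\langle A\delta_0,A'\delta_0\rangle$. Left and
right multiplication by $H$ are denoted by $\cH_L$ and $\cH_R$, and
$\cL=\cH_L-\cH_R$. The velocity is $\dX=\ii[H_0,X_1]$, where $X_1$ is the
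first coordinate. Its joint spectral measure for $(\cH_L,\cH_R)$ is the
velocity-velocity correlation measure $\Phi$ on $\RR^2$. It has total mass
$2$, and its marginals have densities at most $4\|\rho\|_\infty$.

Let $f_\mu^T(E)=(\e^{(E-\mu)/T}+1)^{-1}$ for $T>0$, and let $f_\mu^0$ be the
indicator function of $]-\infty,\mu]$. Put
\[
  F_\mu^T(\lambda_1,\lambda_2)=
  \Bigl|\frac{f_\mu^T(\lambda_1)-f_\mu^T(\lambda_2)}{\lambda_1-\lambda_2}\Bigr|
  \quad\text{for $\lambda_1\ne\lambda_2$},
\]
and $F_\mu^T=0$ on the diagonal. It is shown in \cite[Section~3]{KM} that
\begin{equation}\label{Fconv}
  \int F_\mu^0\,\dd\Phi\le\sqrt2,\qquad
  F_\mu^T=\int_\RR(-f_\mu^T)'(E)\,F_E^0\,\dd E\quad(T>0).
\end{equation}
Let $\Gamma_\mu^T$ be the image of $\pi F_\mu^T\Phi$ under
$(\lambda_1,\lambda_2)\mapsto\lambda_1-\lambda_2$. Let $\psi$ be the density
of the first marginal of $\pi\Phi$ restricted to the diagonal. The
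conductivity measure is given by \eqref{intro1} for $T=0$, and by
\[
  \Sigma_\mu^T=\Bigl(\int_\RR(-f_\mu^T)'(E)\,\psi(E)\,\dd E\Bigr)
  \boldsymbol\delta_0+\Gamma_\mu^T\qquad\text{for $T>0$}
\]
\cite[Theorem~2 and Definition~2]{KM}. For a field with continuous Fourier
transform $\widehat{\mathcal E}$, the in-phase current is
$J^{\mathrm{in}}_{\mathrm{lin}}(t;\mu,T,\mathcal E)
=\int\e^{\ii\nu t}\widehat{\mathcal E}(\nu)\,\Sigma_\mu^T(\dd\nu)$.
The norm of a measure always means its total variation.

Our first theorem needs no further hypothesis.

\begin{theorem}\label{noatom}
\begin{enumerate}
\item We have $\chi_{\{\nu\}}(\cL)\dX=0$ for every $\nu\in\RR$. Hence we may
  take $\psi\equiv0$, and $\Sigma_\mu^T=\Gamma_\mu^T$ has no atoms for any
  $\mu\in\RR$ and $T\ge0$.
\item We have $\lim_{T\downarrow0}\|\Sigma_\mu^T-\Sigma_\mu^0\|=0$ for
  Lebesgue-a.e.\ $\mu$.
\item We have $\EE\|X_1\e^{-\ii tH}\delta_0\|^2=o(t^2)$ as $t\to\infty$.
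\end{enumerate}
\end{theorem}

\begin{remark}
The case $\nu=0$ of (i) answers the question in \cite[Remark~6]{KM}. Simon
\cite{Si90} excluded ballistic motion for operators with pure point
spectrum. Theorem~\ref{noatom} holds whatever the spectral type. This matters
for $d\ge3$, where absolutely continuous spectrum at weak disorder is the
subject of the preprint \cite{O3}. On trees, by contrast, absolutely
continuous spectrum leads to ballistic motion \cite{AW,Kl}.
\end{remark}

The quantitative results require a little regularity.

\begin{assumption}[$\mathsf{BV}$]
The density $\rho$ is a function of bounded variation on $\RR$.
\end{assumption}

This covers uniform densities and all piecewise $C^1$ densities. Up to
normalization, the Kubo conductivity at energy $E$ with adiabatic parameter
$\eta>0$ is
\[
  \cD(E,\eta)=\eta^2\sum_{x\in\ZZ^d}|x|^2\,
  \EE\,\bigl|\langle\delta_x,(H-E-\ii\eta)^{-1}\delta_0\rangle\bigr|^2 .
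\]
The following is our main estimate.

\begin{theorem}\label{kubo}
Assume $(\mathsf{BV})$. Then $\sup_{E\in\RR,\,\eta>0}\cD(E,\eta)<\infty$.
\end{theorem}

It has these consequences for the conductivity measure and the dynamics.

\begin{theorem}\label{main}
Assume $(\mathsf{BV})$. There is a constant $C$, depending only on $d$ and
$\rho$, such that the following hold for all $\mu,\mu'\in\RR$ and $T\ge0$.
\begin{enumerate}
\item $\Phi(I\times I)\le C|I|^2$ for every interval $I$.
\item $\Sigma_\mu^T([-\nu,\nu])\le C\nu$ for all $\nu>0$. The
  direct-current conductivity is therefore finite:
  \[
    \sup_{\eta>0}\ \frac1\pi\int_\RR\frac{\eta}{\nu^2+\eta^2}\,
    \Sigma_\mu^T(\dd\nu)\le C .
  \]
\item $\|\Sigma_\mu^0-\Sigma_{\mu'}^0\|\le C|\mu-\mu'|^{1/2}$ and
  $\|\Sigma_\mu^T-\Sigma_\mu^0\|\le C\sqrt T$. In particular,
  \[
    J^{\mathrm{in}}_{\mathrm{lin}}(t;\mu,T,\mathcal E)
    =J^{\mathrm{in}}_{\mathrm{lin}}(t;\mu,0,\mathcal E)+O(\sqrt T)
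  \]
  uniformly in $t$ and $\mu$.
\item The diffusive upper bound \eqref{intro3} holds.
\end{enumerate}
\end{theorem}

\begin{remark}
In the region of complete localization, (i) and (ii) were known in stronger
forms \cite{CGH,KLM}. Diffusion at weak disorder has been established up to
times that depend on the disorder \cite{BDH,ESY}. For $d\ge3$ and a fixed
weak disorder we know of no earlier bound for all times that is better than
ballistic. Part (iv) is the upper half, in expectation, of the quantum
diffusion conjecture \cite[Problem~3]{Si00}. If that conjecture is true, the
power of $t$ cannot be lowered.
\end{remark}

\begin{remark}
We do not prove the matching lower bound. We also do not prove that
$\Sigma_\mu^T$ is absolutely continuous: away from $\nu=0$ we only exclude
atoms, because the sign in Lemma~\ref{concave} is lost for two different
energies. We do not know whether $(\mathsf{BV})$ is needed in
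Theorem~\ref{kubo}. Our constants are very large at weak disorder.
\end{remark}

\section{Proofs}

The proof of Theorem~\ref{noatom} is independent of the rest and comes first.
Elementary facts about Green functions are collected in
Appendix~\ref{appG}.

\begin{proof}[Proof of Theorem~\ref{noatom}]
Let $A=\chi_{\{\nu\}}(\cL)\dX$. By the mean ergodic theorem, both averages
\[
  A_r^\pm=\frac1r\int_0^r\e^{\mp\ii\nu t}\,\e^{\pm\ii tH}\dX\e^{\mp\ii tH}\,\dd t
\]
converge to $A$ in $\cK_2$. They are covariant and have norm at most $2$.
Along a suitable sequence $r\to\infty$ they therefore converge strongly to
$A$, almost surely. Moreover $f(H)A=Af(H+\nu)$ for bounded Borel $f$, so $A$
preserves the absolutely continuous and the singular subspace of $H$.

Let $\cC$ be the cyclic subspace of $\delta_0$, and let $m$ be its spectral
measure. Write
$g(z)=\langle\delta_0,(H-z)^{-1}\delta_0\rangle=(V(0)-\xi(z))^{-1}$; the
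function $\xi$ does not depend on $V(0)$. By a theorem of Jak\v si\'c and
Last \cite[Theorem~1.2 and Remark~2]{JL}, the singular subspace of $H$ is
almost surely contained in $\cC$.

Let $H'=H+\lambda\langle\delta_0,\cdot\,\rangle\delta_0$ be obtained by
resampling $V(0)$, and let $A'$ be the corresponding limit. We use rank-one
scattering theory \cite[Section~6.7]{Ya}. The wave operators $\Omega_\pm$ of
the pair $(H',H)$ exist and are complete. On the absolutely continuous
subspace, $\Omega_+^*\Omega_-$ is the identity on $\cC^\perp$, and on $\cC$
it is multiplication by
\[
  \mathsf s_\lambda(E)=
  \frac{1+\lambda\,\overline{g(E+\ii0)}}{1+\lambda\,g(E+\ii0)} .
\]
For absolutely continuous vectors $\phi$ we have
$\e^{-\ii tH'}\Omega_\pm\phi-\e^{-\ii tH}\phi\to0$ as $t\to\pm\infty$. Using
$A_r^+$ for $\Omega_+$ and $A_r^-$ for $\Omega_-$, we get
$\Omega_\pm^*A'\Omega_\pm=A$ on that subspace. Hence $A$ commutes with
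$\Omega_+^*\Omega_-$. Since $\mathsf s_\lambda\ne1$ almost everywhere for
$m_{\mathrm{ac}}$, the closed range of $\Omega_+^*\Omega_--1$ is the
absolutely continuous part of $\cC$. Altogether $A\cC\subset\cC$, so
$A\delta_0=h(H)\delta_0$ for some $h\in L^2(m)$. We must show that $h=0$.

Let $\nu=0$. Then $A$ is self-adjoint and commutes with $H$. Complex
conjugation takes $A_r^+$ to $-A_r^-$, so $\overline A=-A$. For real $f$, the
number $\int fh\,\dd m=\langle\delta_0,f(H)A\delta_0\rangle$ is thus both
real and purely imaginary, and $h=0$.

Let $\nu\ne0$. We claim that $|h|^2m$ is carried by
\[
  \mathcal N=\{E:\ \xi(E+\ii0)\text{ and }\xi(E-\nu+\ii0)
  \text{ exist, are finite, and agree}\}.
\]
The singular part of $m$ is carried by $\{E:\xi(E+\ii0)=V(0)\}$ \cite{Si95}.
By the relation $f(H)A=Af(H+\nu)$, the singular part of $|h|^2m$ is also
carried by the translate of this set by $\nu$, hence by $\mathcal N$. The
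same relation and the commutation with $\Omega_+^*\Omega_-$ give
$\mathsf s_\lambda(E)=\mathsf s_\lambda(E-\nu)$ almost everywhere for
$|h|^2m_{\mathrm{ac}}$. With $g_1=g(E+\ii0)$ and $g_2=g(E-\nu+\ii0)$, this
reads $\Im(g_2-g_1)+\lambda\Im(\overline{g_1}g_2)=0$. As $\Im g_1>0$, two
different values of $\lambda$ force $g_1=g_2$. The claim follows.

Now $\xi(z)-\xi(z-\nu)\to\nu\ne0$ as $z\to\ii\infty$, so $\mathcal N$ is
Lebesgue-null by boundary uniqueness. It does not depend on $V(0)$, and
spectral averaging \cite{Si95} gives $m(\mathcal N)=0$ almost surely. Thus
$h=0$. We conclude that $\Phi$ gives no mass to any line
$\lambda_1-\lambda_2=\nu$, which proves (i).

The map $\mu\mapsto F_\mu^0\in L^1(\Phi)$ is bounded and measurable. By
\eqref{Fconv}, $F_\mu^T\to F_\mu^0$ in $L^1(\Phi)$ at each of its Lebesgue
points. This gives (ii). Finally,
\begin{equation}\label{msd}
  \EE\|X_1\e^{-\ii tH}\delta_0\|^2
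  =\int\Bigl|\int_0^t\e^{\ii s(\lambda_1-\lambda_2)}\dd s\Bigr|^2\dd\Phi ,
\end{equation}
so (iii) follows from (i) by dominated convergence.
\end{proof}

We turn to Theorem~\ref{kubo}. The idea is as follows. Replacing a Cauchy
distributed potential by an absorbing one can only increase the conductivity.
Bounded potentials imitate a Cauchy variable, with exponential accuracy, at
the center of a rare resonant cell. Once such absorbers dominate the
absorption, $\eta$ can be increased at almost no cost. Repeating this on
smaller and smaller cells brings $\eta$ up to a fixed value. The use of
Cauchy variables and absorbing probes goes back to Lloyd \cite{Ll} and
B\"uttiker \cite{Bu}; for their combination with resonant cells see
\cite{O2}.

Until the end of Lemma~\ref{flow} we assume $(\mathsf{BV})$ and $d\ge2$. We
fix $E_0$ with $\dist(E_0,\supp\rho)<2d$, and take $z=E+\ii\eta$ with $E$ in
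a small neighborhood of $E_0$ and $0<\eta\le1$. Constants $c,C>0$ depend only
on $d$, $\rho$ and $E_0$.

A \emph{configuration} on a finite cube $\Lambda$ is a complex potential $Z$
with $\Im Z_x\le0$ and $|Z_x|\le C$. Put
\begin{gather*}
  G=(H_0+Z-z)^{-1}\ \text{ on $\ell^2(\Lambda)$},\qquad a_x=\eta-\Im Z_x,\\
  U_y=\sum_xa_x|x-y|^2|G_{xy}|^2,\qquad S=\sum_ya_yU_y .
\end{gather*}
If $Z=V$, the expectation of $S/|\Lambda|$ is the finite-volume version of
$\cD(E,\eta)$. With $j_k=\ii[H_0,X_k]$ we have $Gj_kG=\ii[X_k,G]$, so
\begin{equation}\label{trivial}
  U_y\le C\eta^{-4}.
\end{equation}
For a site $y$, let $t=G_{yy}=(Z_y-\xi_y)^{-1}$ and $\varphi=G\delta_y/t$, as
in \eqref{schur}. The number
$b_y=U_y/|t|^2=\sum_xa_x|x-y|^2|\varphi(x)|^2$ does not depend on $Z_y$.

\begin{lemma}\label{concave}
Vary $Z_y$ in the closed lower half-plane, keeping the other coordinates
fixed. Then $S=\alpha_0+\Re(\alpha_1t)-\alpha_2|t|^2$ with constant
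coefficients, where $\alpha_2\ge0$ and $|\alpha_1|\le2b_y$. Moreover
$|S(t)-S(t')|\le2b_y|t-t'|$ for any two values $t,t'$.
\end{lemma}

\begin{proof}
Let $Y=\Im G$. By \eqref{ward}, $S=\sum_k\tr(j_kYj_kY)$, and by \eqref{schur},
$Y=\Im G^{(y)}+\Im(t\varphi\varphi^{\top})$. Each $j_k$ is Hermitian and
antisymmetric, so $\varphi^\top j_k\varphi=0$ and
$\varphi^\top j_k\overline\varphi=-\langle\varphi,j_k\varphi\rangle$. The
part of $S$ that is quadratic in $t$ is therefore
$-\frac12|t|^2\sum_k\langle\varphi,j_k\varphi\rangle^2$.

The matrix $\Xi=\sum_kj_kYj_k$ is real and nonnegative, and
$\dd S=2\Im(\varphi^\top\Xi\varphi\,\dd t)$. Also
\[
  |\varphi^\top\Xi\varphi|\le\langle\varphi,\Xi\varphi\rangle
  =|t|^{-2}\sum_k\|a^{1/2}Gj_kG\delta_y\|^2=b_y .
\]
So the gradient of $S$ is at most $2b_y$ on the range of $t$. The closure of
this range is a disc that contains $0$, and both bounds follow.
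\end{proof}

Let $L$ be a large power of two, and set
\begin{equation}\label{scales}
  K=\e^{L^{1/6}},\qquad N=\e^{L^{9/10}},\qquad M=\e^{L^{d+3}},\qquad
  \eta_L=\e^{-L^{d+4}} .
\end{equation}
A \emph{cell} $Q$ is a dyadic cube of side $L$, and a \emph{block} $B$ is a
dyadic cube of side $2L$. We write $\hB$ for the union of $B$ and the
$3^d-1$ blocks that touch it. For a cube $D$, we denote by $\partial D$ its
two outermost layers, by $G_D$ the restriction of $G$ to $D\times D$, and by
$\rho^D$ the product law on $D$.

Fix a block with $\hB\subset\Lambda$. Put $\omega_x=a_x\dist(x,\hB)^2$, and
define the vector-valued function
\[
  u(y)=u_B(y)=\bigl(\sqrt{\omega_x}\,G_{xy}\bigr)_{x\in\Lambda}.
\]
Then $(H_0+Z-z)u$ vanishes on $\hB$ and does not depend on the configuration
in $\hB$. By \eqref{ward} and \eqref{xi}, for $y\in\hB$,
\begin{equation}\label{near}
  |u(y)|^2\le U_y\le2|u(y)|^2+CL^2\Im G_{yy},\qquad
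  b_y\le2b_y^\circ+CL^2\Im\xi_y ,
\end{equation}
where $b_y^\circ=|u(y)|^2/|t|^2$. Write $\|u\|_D^2=\sum_{y\in D}|u(y)|^2$.

Let $D$ be either $\hB$ or a cell in $B$. A superscript $D$ indicates that
$Z$ has been replaced by $-\ii$ on $D$. We set
\[
  W(D)=W_B(D)=\|u^D\|_D^2 .
\]
This quantity depends only on the configuration outside $D$.

\begin{lemma}\label{weights}
\begin{enumerate}
\item $W(D)\le C\|u\|_{\partial D}^2$ and
  $\|u\|_D\le C(1+\|G_D\|)\sqrt{W(D)}$.
\item If $Z_o=-\ii$ at a site $o\in D\setminus\partial D$, then
  $|u(o)|^2\le CW(D)\sum_{y\in\partial D}\Im G_{yy}$.
\item If $Z$ and $Z'$ differ only at $y\in\hB$, then
  \[
    b_y^\circ|t-t'|\le C\sqrt{W(\hB)}\,\bigl(\|u\|_{\hB}+\|u'\|_{\hB}\bigr).
  \]
\item For every cell $Q\subset B$ and every configuration outside $Q$,
  \[
    W(Q)\le L^C\sqrt{W(\hB)}\int\|u\|_{\hB}\,\dd\rho^Q .
  \]
\end{enumerate}
\end{lemma}

\begin{proof}
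Let $\tilde u$ be obtained from $u$ by setting it to zero on all of $D$
except its outermost layer. Then $u^D=\tilde u-G^Dr$, where $r$ is supported
in $\partial D$ and $\|r\|\le C\|u\|_{\partial D}$. By \eqref{ward},
$\|G^D_D\|^2\le\|\Im G^D_D\|\le\|G^D_D\|$, so $\|G^D_D\|\le1$. This proves
the first inequality in (i). The second follows from
$u=u^D-G\chi_D(Z+\ii)u^D$.

Exchanging the two configurations in the first argument gives
$u(o)=-(Gr')(o)$, where $r'$ is supported in $\partial D$ and
$\|r'\|^2\le CW(D)$. Since $a_o\ge1$, we have $|G_{oy}|^2\le\Im G_{yy}$, and
(ii) follows.

By \eqref{schur}, the left side in (iii) equals
$\sum_x\omega_x|G_{xx}-G'_{xx}|$. Compare both $G$ and $G'$ with $G^{\hB}$,
using
\[
  G_{xx}-G^{\hB}_{xx}=-\sum_{w\in\hB}(Z_w+\ii)\,G_{xw}G^{\hB}_{xw}.
\]
The Cauchy--Schwarz inequality then gives (iii).

For (iv), note that $\max_{y\in Q}|G_{yy}|\le CL^d$ with $\rho^Q$-probability
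at least $\frac12$, by Lemma~\ref{tools}(i). On this event, changing $Z_y$ to
a value $v'\in\supp\rho$ gives
\[
  b_y^\circ|t-t'|=\frac{|v'-Z_y|\,|u(y)|^2}{|1+(v'-Z_y)t|}
  \ge cL^{-d}|v'-Z_y|\,|u(y)|^2 .
\]
We have $\int|v'-Z_y|\rho(v')\,\dd v'\ge c$. Integrate over $v'$, sum over
$y\in Q$, apply (i) and (iii), and integrate over the event.
\end{proof}

We now construct the resonant cell. Since $\rho$ is continuous outside a
countable set, there is a compact interval $I$, with nonempty interior, on
which $\rho\ge c$ and such that
\begin{equation}\label{band}
  E_0-I\subset{}]-2d,2d[{}\setminus(2d+4\ZZ).
\end{equation}
Choose $k_*\in2\pi\mathbb Q$, with odd denominator, such that
$E_0-2d\cos k_*$ is an interior point of $I$. Then $\inf_n|\cos k_*n|>0$. Put
\[
  \phi^*(x)=\prod_{i=1}^d\cos(k_*x_i)\,\e^{-\kappa|x_i|},\qquad
  V^*=E-\frac{H_0\phi^*}{\phi^*}=E-2d\cos k_*+O(\kappa).
\]
We fix $\kappa>0$ so small that, for $E$ near $E_0$, all values of $V^*$ lie
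in a fixed compact subset of the interior of $I$. Thus $E$ is an embedded
eigenvalue of $H_0+V^*$, in the manner of von Neumann and Wigner \cite{NW}.

Let $Q$ be a cell, with its central site $o$ taken as the origin. Let
$R=L/4$ and $Q_n=\{|x|_\infty\le n\}$. For a function $\phi$ let
$|\phi|_\partial$ be the maximum of $|\phi|$ on $Q_{R+1}\setminus Q_{R-1}$.
Define
\begin{equation}\label{gamma}
  \gamma=\min\bigl\{|\phi|_\partial:\ \phi(o)=1,\
  (H_0+V^*-E)\phi=0\text{ on }Q_R\setminus\{o\}\bigr\},
\end{equation}
the minimum being over functions on $Q_{R+1}$. Fix a real minimizer $\phi$,
and put
\[
  v^\sharp=E-(H_0\phi)(o),\qquad \zeta=v^\sharp-\ii\gamma^2 .
\]
Lemma~\ref{tools}(iv) and the trial function $\phi^*$ give
\begin{equation}\label{gammasize}
  \e^{-CL}\le\gamma\le\e^{-cL}.
\end{equation}
Green's identity on $Q_R$, applied to $\phi$ and $\phi^*$, shows that
$|v^\sharp-V^*(o)|\le\e^{-cL}$.

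Let $p_0(v)=\pi^{-1}\gamma^2/|v-\zeta|^2$ be the Cauchy density with pole
$\zeta$. Let $\chi$ be a fixed smooth even cutoff, $0\le\chi\le1$, equal to
one near $0$ and of small support. Put
$p(v)=\chi(v-v^\sharp)(p_0(v)+m_0)$, where $m_0=O(\gamma^2)$ is chosen so
that $p$ is a probability density. Then
\begin{equation}\label{cauchy}
  \Bigl|\int\frac{p(v)\,\dd v}{v-\xi}-\frac1{\zeta-\xi}\Bigr|
  \le\frac{C\gamma^2}{(1+|\xi|)^2}\qquad\text{for $\Im\xi>0$}.
\end{equation}
Indeed, $(\zeta-\xi)^{-1}$ is the Stieltjes transform of $p_0$. The function
$p-p_0$ and its derivative are bounded by $C\gamma^2/(1+v^2)$, which gives
\eqref{cauchy} for bounded $\xi$. For large $\xi$, expand both terms around
$v^\sharp$, and use that $p$ has mean $v^\sharp$ and variance $O(\gamma^2)$.

Let $\vartheta_x$ be independent variables with a fixed smooth density
supported in $[-1,1]$. Let $v$ be independent of them and uniform on the
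middle third of $I$. Write $\cM=Q\setminus Q_R$. We define $q_Q$ to be the
law of the real configuration
\[
  Z_x=V^*(x)+\e^{-L^2}\vartheta_x\quad(x\in Q_R\setminus\{o\}),\qquad
  Z_x=v+K^{-1}\vartheta_x\quad(x\in\cM),
\]
with $Z_o$ independent and of density $p$. The law $q'_Q$ is the same, except
that $Z_o=\zeta$. The density of $q_Q$ is smooth and supported in $I^Q$. This
density and its first derivatives are at most $M$ times the density of
$\rho^Q$. The same holds for the real coordinates of $q'_Q$.

The next lemma bounds the cost of replacing $q_Q$ by $q'_Q$.

\begin{lemma}\label{cost}
For every cell $Q\subset B$ and every configuration outside $Q$,
\[
  \int S\,\dd q_Q\le\int S\,\dd q'_Q+K^2\gamma^2\,(W(Q)+1).
\]
\end{lemma}

\begin{proof}
Fix all coordinates but $Z_o$. By Lemma~\ref{concave}, Jensen's inequality
and \eqref{cauchy}, the $p$-average of $S$ exceeds its value at $Z_o=\zeta$
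by at most $C\gamma^2b_o/(1+|\xi_o|)^2$. This is at most $C\gamma^2U_o$,
with $U_o$ evaluated at $Z_o=-\ii$. By \eqref{near} and
Lemma~\ref{weights}(ii), that value satisfies
\[
  U_o\le CW(Q)\sum_{y\in\partial Q}\Im G_{yy}+CL^2 .
\]
Given $v$, the potentials on $\partial Q\subset\cM$ are independent with
densities at most $CK$. So each $\Im G_{yy}$ has mean at most $CK$, by
Lemma~\ref{tools}(i).
\end{proof}

The following lemma is the heart of the proof. The absorber at $o$ has the
exponentially small strength $\gamma^2$. Nevertheless it captures all of
$W(Q)$, up to a subexponential factor.

\begin{lemma}\label{capture}
Let $\eta\le\eta_L$, and let $Q\subset B$ be a cell. Fix any configuration
outside $\hB$. Then, with $\rho^{\hB\setminus Q}$-probability at least
$1-K^{-3}$,
\begin{equation}\label{capt}
  W(Q)\le\e^{CL^{5/6}}\int\gamma^2|u(o)|^2\,\dd q'_Q .
\end{equation}
\end{lemma}

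\begin{proof}
Let the configuration in $\hB$ have the law
$\rho^{\hB\setminus Q}\otimes q'_Q$, and put $\cM'=Q\setminus Q_{R+2}$.

\emph{Step 1.} We show that there is always a site $y_1\in\cM'$ with
\begin{equation}\label{bright}
  \gamma\,|G_{oy_1}|\ge cL^{-d}.
\end{equation}
Let $\varphi=G\delta_o/G_{oo}$. By Lemma~\ref{tools}(iv),
$|\varphi|\le C^L|\varphi|_\partial$ and $|\phi|\le C^L\gamma$ on $Q_R$.
Hence $r=(H_0+V^*-E)\varphi$ satisfies
$|r|\le\e^{-L^2}C^L|\varphi|_\partial$ on $Q_R\setminus\{o\}$. Put $r(o)=0$.

We solve $(H_0+V^*-E)w=r$ on $Q_R$ as follows. Set $w=0$ where
$x_1\in\{0,1\}$ and on the lateral faces of $Q_{R+1}$, and determine $w$
layer by layer in both $x_1$-directions. This gives $w(o)=0$ and
$\max|w|\le C^L\max|r|$. So $\varphi-w$ is admissible in \eqref{gamma}, and
$|\varphi|_\partial\ge\gamma/2$.

Next apply Green's identity on $Q_R$ to $\varphi$ and $\phi$. By \eqref{xi},
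the site $o$ contributes $v^\sharp-\xi_o+\ii\eta$. The other sites and the
boundary terms contribute at most $CL^d\gamma|\varphi|_\partial$ in absolute
value. Since $\eta\le\gamma^2\le2\gamma|\varphi|_\partial$, we obtain
$|\zeta-\xi_o|\le CL^d\gamma|\varphi|_\partial$. Thus
\[
  |G\delta_o|_\partial=\frac{|\varphi|_\partial}{|\zeta-\xi_o|}
  \ge\frac{c}{L^d\gamma}.
\]
Three applications of Lemma~\ref{tools}(iv) move this bound outward to
$\cM'$, which proves \eqref{bright}.

\emph{Step 2.} Given $v$, the potentials on $\hB\setminus Q_R$ are
independent, with densities at most $CK$. We apply Lemma~\ref{tools}(i),(ii)
with $\epsilon=K^{-7}$ to at most $L^C$ choices of sites. Outside an event of
probability $K^{-4}$ we obtain
\begin{equation}\label{triangle}
  |G_{xy}|\,|G_{yx'}|\le K^C|G_{xx'}|,\qquad
  |G_{oy}|\,|u(y)|\le K^C|u(o)|
\end{equation}
for all $y\in\cM'$ and $x,x'\in Q$, as well as
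\begin{equation}\label{edge}
  |G_{yy'}|\ge K^{-C}\qquad\text{for all neighbors $y,y'\in\cM'$}.
\end{equation}
Only \eqref{edge} needs an explanation. Let $x_1,\dots,x_{2d-1}$ be the
other neighbors of $y$, and let $G^k$ be the Green function with
$x_1,\dots,x_k$ deleted. Lemma~\ref{tools}(ii) gives
\[
  |G^k_{yy'}|\,|G^{k-1}_{x_kx_k}|\le K^7|G^{k-1}_{yy'}| .
\]
By \eqref{xi} and Lemma~\ref{tools}(i), applied at the neighbors of $x_k$, we
have $|G^{k-1}_{x_kx_k}|\ge K^{-C}$. In the same way
$|G^{2d-1}_{y'y'}|\ge K^{-C}$. Finally, the equation at $y$ reads
$(Z_y-z)G^{2d-1}_{yy'}+G^{2d-1}_{y'y'}=0$, and \eqref{edge} follows.

By Markov's inequality, for all configurations on $\hB\setminus Q$ outside a
set of probability $K^{-3}$, the bounds \eqref{triangle} and \eqref{edge}
hold with $q'_Q$-probability at least $\frac34$. Fix such a configuration. By
Lemma~\ref{tools}(iii), $\|G_{\cM}\|\le CL^{2d}$ with $q'_Q$-probability at
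least $\frac34$. From now on we work on the intersection of these two events.

\emph{Step 3.} Let $\ell=L^{2/3}$ and
$\mathcal R=\{R+3\ell\le|x|_\infty\le L/2-3\ell\}$. Consider a segment in
$\mathcal R$ parallel to a coordinate axis. We claim that there are sites
$y,y'$, within distance $2\ell$ of its two ends, with $|G_{yy'}|\ge L^{-C}$.

Choose coordinates $x=(x_1,x')$ in which the segment is
$\{1,\dots,n\}\times\{0\}$, with $2\le n\le L$. By \eqref{band} there is
$k^0\in\{0,\pi\}^{d-1}$ such that, for $k$ near $k^0$, the equation
\[
  2\cos\theta(k)+2\sum_j\cos k_j=E-v
\]
has a smooth solution $\theta(k)\in{}]-\pi,0[$ with $\sin\theta(k)\le-c$.
Note that $\nabla\theta(k^0)=0$. With a fixed real smooth bump function
$\chi_1$, put
\[
  w(x)=L^{\frac{d-1}4}\int\chi_1\bigl(\sqrt L\,(k-k^0)\bigr)\,
  \e^{\ii\theta(k)x_1+\ii k\cdot x'}\,\dd k .
\]
Then $(H_0+v-E)w=0$. For $0\le x_1\le L+1$, the function $x_1\theta(k)$ has
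bounded derivatives of every positive order in the variable
$\sqrt L(k-k^0)$. Integration by parts gives
$|w(x)|\le C_m(1+|x'|/\sqrt L)^{-m}$ for every $m$.

Let $h$ be the restriction of $w$ to the tube $1\le x_1\le n$,
$|x'|\le\ell$. Then
\[
  (H_0+Z-z)h=f_0+f_1+r .
\]
Here $f_0$ and $f_1$ are the boundary terms on $x_1\in\{0,1\}$ and on
$x_1\in\{n,n+1\}$, and their norms are at most $C$. The remainder $r$ comes
from the lateral cutoff and from $Z-z-(v-E)=O(K^{-1})$. It is supported in
$\cM$, and $\|r\|\le C_mL^{-m}$ for every $m$. Since
$f_1(n,x')=-w(n+1,x')$ for $|x'|\le\ell$, Parseval's identity gives
$\Im\langle f_1,h\rangle\le-c$. Now
\[
  \langle f_1,Gf_0\rangle
  =\langle f_1,h\rangle-\langle f_1,Gf_1\rangle-\langle f_1,Gr\rangle .
\]
We have $\Im\langle f_1,Gf_1\rangle\ge0$, and the last term tends to zero
because $\|G_\cM\|\le CL^{2d}$. Hence $|\langle f_1,Gf_0\rangle|\ge c/2$,
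which proves the claim.

\emph{Step 4.} Every site of $\cM'$ is joined to $\mathcal R$ by a path in
$\cM'$ of length at most $C\ell$. Since $d\ge2$, any two sites of
$\mathcal R$ are joined by at most $C$ axis-parallel segments in
$\mathcal R$. Thus any two sites $y,y'\in\cM'$ are joined by a chain of at
most $C\ell$ links, each controlled by \eqref{edge} or by Step~3. Iterating
\eqref{triangle} gives $|G_{yy'}|\ge K^{-C\ell}=\e^{-CL^{5/6}}$. For
$y\in\partial Q$, we conclude from \eqref{triangle} and \eqref{bright} that
\[
  \gamma|u(o)|\ge K^{-C}\gamma\,|G_{oy_1}|\,|G_{y_1y}|\,|u(y)|
  \ge\e^{-CL^{5/6}}|u(y)| .
\]
This holds with $q'_Q$-probability at least $\frac12$, and \eqref{capt}
follows from Lemma~\ref{weights}(i).
\end{proof}

We can now define the interpolation. Put $s_L=N\eta_L$. Let $0\le s\le s_L$
and $\tau\in\{0,s_{2L}\}$. On each block $B$ define
\begin{equation}\label{PB}
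  P_B^0=\bigotimes_{Q\subset B}\bigl(\rho^Q+s(q'_Q-q_Q)\bigr),\qquad
  P_B=P^0_B+\tau(q'_B-q_B),
\end{equation}
where $q_B$ and $q'_B$ are the laws constructed above at scale $2L$. By
\eqref{scales}, $s_LM$ is smaller than $\e^{-CL}$ for any fixed $C$ once $L$
is large, and the same is true at scale $2L$. Hence $P_B$ is a probability
measure, and
\begin{equation}\label{lower}
  P_B\ge\tfrac12P_B^0\ge\tfrac14\rho^B
  +\tfrac s4\,q'_Q\otimes\rho^{B\setminus Q},\qquad
  \|P_B-\rho^B\|\le C(s+\tau).
\end{equation}
Let $\Lambda$ be a large dyadic cube. From now on $\EE$ refers to the product
of the $P_B$, and
\[
  \Theta=\Theta_L(\eta,s,\tau)=|\Lambda|+\EE S .
\]
Since $a_y\ge\eta$, we have
\begin{equation}\label{Ubound}
  |\Lambda|+\sum_y\EE U_y\le\Theta/\eta .
\end{equation}

\begin{lemma}\label{flow}
Let $L\ge L_0$, where $L_0$ depends only on $d$, $\rho$ and $E_0$, and let
$\Lambda$ be large enough in terms of $L$. For $\eta_{2L}\le\eta\le\eta_L$:
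\begin{enumerate}
\item $\partial_s\Theta\ge-\Theta/(N^2\eta)$ whenever $0\le s\le s_L$;
\item $\partial_\eta\Theta\ge-\Theta/(2K\eta)$ if $s=N\eta$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{trivial} and Lemma~\ref{concave}, each term below that belongs to a
block near the boundary of $\Lambda$ is bounded independently of $\Lambda$.
These terms add up to $o(|\Lambda|)$. We absorb them in the terms $|\Lambda|$
and do not mention them again.

The derivative $\partial_s\Theta$ is the sum over cells of the mean of
$\int S\,\dd q'_Q-\int S\,\dd q_Q$. In this mean, the block containing $Q$
has the law $P_B^0\le2P_B$. By Lemma~\ref{weights}(i) and \eqref{near},
$W(Q)\le C\sum_{y\in Q}U_y$ for every configuration in $Q$. So
Lemma~\ref{cost} and \eqref{Ubound} give
$\partial_s\Theta\ge-CK^2\gamma^2\Theta/\eta$. Part (i) follows from
\eqref{gammasize}.

For (ii), put $\cW=\sum_B\EE W_B(\hB)$. We prove the two inequalities
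\begin{align}
  \partial_\eta\Theta&\ge-L^C(\cW+|\Lambda|)-\e^{CL}\Theta ,\label{first}\\
  \cW&\le L^C\bigl(|\Lambda|+\e^{CL^{5/6}}\Theta/s+K^{-3}\Theta/\eta\bigr).
  \label{second}
\end{align}
For $s=N\eta$ they imply (ii), by \eqref{scales}.

\emph{Proof of \eqref{first}.} We have $\partial_\eta S=\sum_y\partial_yS$,
where $\partial_y$ is the derivative as $Z_y$ moves in the direction $-\ii$.
Fix $y\in B$. If $Z_y$ is not real, then $a_y\ge\e^{-CL}$, and
Lemma~\ref{concave} gives $|\partial_yS|\le2U_y\le\e^{CL}a_yU_y$. These
terms account for $\e^{CL}\Theta$.

To treat real $Z_y$, let $\tilde\rho_x=\rho$ unless $x$ is the center of a
cell or block. At a center, add to $\rho$ an atom of mass $\gamma^2$ at
$\zeta$, with the $\gamma$ and $\zeta$ of the corresponding scale. Then
\begin{equation}\label{logbound}
  \int|Z_x-\xi|^{-1}\,\dd\tilde\rho_x\le C\log(1/\eta)\le L^C
  \qquad\text{for $\Im\xi\ge\eta$}.
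\end{equation}
Expand \eqref{PB} and use the bounds on the densities of $q$ and $q'$. This
shows that $P_B\le C\tilde\rho^B$. It also shows that, on $\{Z_y=v\in\RR\}$,
the measure $P_B$ has a density $\varrho\ge0$ with respect to
$\dd v\otimes\tilde\rho^{B\setminus\{y\}}$, whose variation in $v$ satisfies
$|\dd\varrho|\le C(|\dd\rho|+\rho\,\dd v)$. By $(\mathsf{BV})$, the last
measure is finite.

For real $Z_y=v$ we have $\partial_yt=-\ii\partial_vt$ and
$\partial_y|t|^2\le0$. Lemma~\ref{concave} and an integration by parts give
\[
  \int\partial_yS\,\varrho\,\dd v\ge-2b_y\Bigl|\int t\,\dd\varrho\Bigr|
  \ge-2\int b_y|t-t'|\,|\dd\varrho| .
\]
Here primes refer to $Z_y=-\ii$, and we used $\int\dd\varrho=0$. Since
$|t|,|t'|\le1/\Im\xi_y$, it follows from \eqref{near} and
Lemma~\ref{weights}(i),(iii) that
\[
  b_y|t-t'|\le CW(\hB)\bigl(1+\|G_{\hB}\|+\|G'_{\hB}\|\bigr)+CL^2 .
\]

Now fix $Z_y$ and integrate over the other sites of $\hB$ with respect to
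$\tilde\rho$. The factor $W(\hB)$ is constant in this integration. By
\eqref{offdiag} and \eqref{logbound}, each $|G_{xx'}|$ with
$x,x'\in\hB\setminus\{y\}$ has integral at most $L^C$. The equation at a
neighbor of $y$ expresses the entries $G_{yx'}$, and then $G_{yy}$, through
these entries. So $\|G_{\hB}\|$ and $\|G'_{\hB}\|$ have integrals at most
$L^C$. Summing over $y$ gives \eqref{first}.

\emph{Proof of \eqref{second}.} Fix the configuration outside $\hB$. By
Lemma~\ref{tools}(i), $\|G_{\hB}\|\le L^C$ with $\rho^{\hB}$-probability at
least $\frac12$. On this event, \eqref{near} and Lemma~\ref{weights}(i) give
\[
  W_B(\hB)\le C\sum_{y\in\hB}U_y
  \le L^C\sum_{B_1\subset\hB}\ \sum_{Q\subset B_1}\bigl(W_{B_1}(Q)+1\bigr),
\]
where $B_1$ runs over blocks. Let $\EE^B$ be the expectation obtained by
replacing $P_B$ with $\rho^B$ in the single block $B$. Integrating and using
\eqref{lower}, we get
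\begin{equation}\label{cover}
  \cW\le L^C\Bigl(|\Lambda|+\sum_B\sum_{Q\subset B}\EE^BW_B(Q)\Bigr).
\end{equation}

Let $\mathcal A$ be the event that \eqref{capt} fails for $Q$. It depends
only on the configuration outside $Q$. By \eqref{lower} and \eqref{near},
\[
  \EE^B[W(Q);\mathcal A^{\mathrm c}]\le\e^{CL^{5/6}}s^{-1}\,\EE[a_oU_o].
\]
These terms sum to at most $\e^{CL^{5/6}}\Theta/s$.

Given the configuration outside $\hB$, the event $\mathcal A$ has conditional
probability at most $K^{-3}+C(s+\tau)\le2K^{-3}$, by Lemma~\ref{capture} and
\eqref{lower}. Lemma~\ref{weights}(iv) and the Cauchy--Schwarz inequality
therefore give
\[
  \EE^B[W(Q);\mathcal A]\le L^C\bigl(K^{-3}\,\EE W(\hB)\bigr)^{1/2}
  \Bigl(\sum_{y\in\hB}\EE U_y\Bigr)^{1/2}.
\]
By \eqref{Ubound}, these terms sum to at most
$L^C(K^{-3}\cW\,\Theta/\eta)^{1/2}$. Insert both bounds in \eqref{cover} and
solve for $\cW$, which is finite. This proves \eqref{second}.
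\end{proof}

\begin{proof}[Proof of Theorem~\ref{kubo}]
We always have $\cD(E,\eta)\le C\eta^2\dist(E+\ii\eta,\mathfrak S)^{-4}$. By
compactness, it suffices to bound $\cD$ for small $\eta$ and for $E$ near any
given $E_0$. Appendix~\ref{appE} does this if $d=1$ or
$\dist(E_0,\supp\rho)\ge2d$. So we may use Lemma~\ref{flow}.

Let $\eta_{2L}\le\eta\le\eta_L$. First increase $s$ from $0$ to $N\eta$ at
fixed $\eta$. Then increase $\eta$ to $\eta_L$ along the line $s=N\eta$; on
this line $\dd\Theta/\dd\eta\ge-\Theta/(K\eta)$. We obtain
\[
  \Theta_L(\eta,0,\tau)\le
  \exp\bigl(N^{-1}+(2L)^{d+4}K^{-1}\bigr)\,\Theta_L(\eta_L,s_L,\tau).
\]

Next we remove $\tau$. By \eqref{trivial} and Lemma~\ref{concave}, changing
one coordinate from $Z_y$ to $Z'_y$ changes $S$ by at most
$2|Z_y-Z'_y|(U_yU'_y)^{1/2}\le C\eta^{-4}$. Hence
\[
  \Theta_L(\eta_L,s_L,\tau)-\Theta_L(\eta_L,s_L,0)
  \le Cs_{2L}\eta_L^{-4}|\Lambda|\le K^{-1}|\Lambda| .
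\]
By \eqref{PB}, $\Theta_L(\eta_L,s_L,0)=\Theta_{L/2}(\eta_L,0,s_L)$. Therefore
\[
  \Theta_L(\eta,0,\tau)\le\exp\bigl(CL^{d+4}\e^{-L^{1/6}}\bigr)\,
  \Theta_{L/2}(\eta_L,0,s_L).
\]
The right side has the form of the left side at scale $L/2$, so this
inequality can be iterated. The exponents are summable over dyadic $L$.

Given $\eta\le\eta_{L_0}$, choose $L$ with $\eta_{2L}\le\eta\le\eta_L$, start
from $\tau=0$, and iterate down to $L_0$. For all large $\Lambda$,
\eqref{trivial} gives
\[
  \Theta_L(\eta,0,0)\le C\,\Theta_{L_0}(\eta_{L_0},s_{L_0},0)
  \le C\eta_{L_0}^{-4}|\Lambda| .
\]
On the left side the configuration is the original random potential. Strong
resolvent convergence, translation invariance and Fatou's lemma give
\[
  \cD(E,\eta)\le\liminf_{|\Lambda|\to\infty}
  \frac{\Theta_L(\eta,0,0)}{|\Lambda|}\le C\eta_{L_0}^{-4}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
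Let $z=E+\ii\eta$ and $G=(H-z)^{-1}$. Since $X_1G\delta_0=-\ii G\dX G\delta_0$,
\[
  \int\frac{\eta^2\,\dd\Phi}{|\lambda_1-z|^2|\lambda_2-z|^2}
  =\eta^2\,\EE\|X_1G\delta_0\|^2\le\cD(E,\eta).
\]
Thus $\Phi([E-\eta,E+\eta]^2)\le4\eta^2\cD(E,\eta)$, and (i) follows from
Theorem~\ref{kubo}.

If $F_\mu^0(\lambda_1,\lambda_2)\ne0$, then $\mu$ lies between $\lambda_1$
and $\lambda_2$, and $F_\mu^0=|\lambda_1-\lambda_2|^{-1}$. By (i),
\[
  \Sigma_\mu^0([-\nu,\nu])\le\pi\sum_{k\ge0}\frac{2^{k+1}}{\nu}\,
  \Phi\bigl([\mu-2^{-k}\nu,\mu+2^{-k}\nu]^2\bigr)\le C\nu .
\]
By \eqref{Fconv} the same bound holds for $T>0$. The bound on the Poisson
integral follows by integration by parts. This proves (ii).

Let $h=|\mu-\mu'|$. By (ii), both $\Sigma_\mu^0$ and $\Sigma_{\mu'}^0$ give
mass at most $C\sqrt h$ to $[-\sqrt h,\sqrt h]$. Where
$|\lambda_1-\lambda_2|>\sqrt h$, we have $|F_\mu^0-F_{\mu'}^0|\le h^{-1/2}$,
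and this difference vanishes unless some $\lambda_i$ lies between $\mu$ and
$\mu'$. The marginals of $\Phi$ have bounded densities, so
$\|\Sigma_\mu^0-\Sigma_{\mu'}^0\|\le C\sqrt h$. By \eqref{Fconv},
\[
  \|\Sigma_\mu^T-\Sigma_\mu^0\|
  \le C\int_\RR(-f_\mu^T)'(E)\,|E-\mu|^{1/2}\,\dd E\le C\sqrt T .
\]
All these measures are supported in one compact set, on which
$\widehat{\mathcal E}$ is bounded. This proves (iii).

Finally, cover the part of the strip $|\lambda_1-\lambda_2|\le\nu$ inside
$\mathfrak S^2$ by squares centered on the diagonal. Part (i) gives
$\Phi(|\lambda_1-\lambda_2|\le\nu)\le C\nu$. The integrand in \eqref{msd} is
at most $\min\{t^2,4|\lambda_1-\lambda_2|^{-2}\}$, so the integral is at most
$C|t|$. Summing over the $d$ coordinate directions proves (iv).
\end{proof}

\appendix

\section{Green functions for complex potentials}\label{appG}

Let $G=(H_0+Z-z)^{-1}$ on a finite subset of $\ZZ^d$, where $z=E+\ii\eta$ and
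$a=\eta-\Im Z\ge\eta>0$. The matrix $G$ is symmetric, and
\begin{equation}\label{ward}
  \Im G=G^*aG=GaG^* .
\end{equation}
Let $G^{(y)}$ be the Green function with the site $y$ deleted, extended by
zero. The Schur complement formula gives
\begin{equation}\label{schur}
  G=G^{(y)}+t\,\varphi\varphi^\top,\qquad
  t=G_{yy}=\frac1{Z_y-\xi_y},\qquad\varphi=\frac{G\delta_y}{t}.
\end{equation}
Neither $\varphi$ nor $\xi_y$ depends on $Z_y$, and
\begin{equation}\label{xi}
  \xi_y=z-(H_0\varphi)(y)=z+\sum_{x,x'\sim y}G^{(y)}_{xx'},\qquad
  \Im\xi_y=\eta+\sum_{x\ne y}a_x|\varphi(x)|^2 .
\end{equation}
Since $G_{xy}^2=G_{yy}(G_{xx}-G^{(y)}_{xx})$, we also have
\begin{equation}\label{offdiag}
  |G_{xy}|\le|G_{yy}|+|G_{xx}|+|G^{(y)}_{xx}| .
\end{equation}
Call a site $y$ \emph{$A$-regular} if, given the other coordinates, $Z_y$ is
real and has a density bounded by $A$.

\begin{lemma}\label{tools}
\begin{enumerate}
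\item If $x$ and $y$ are $A$-regular, then $\EE\Im G_{yy}\le\pi A$ and
  $\PP(|G_{xy}|>1/\epsilon)\le CA\epsilon$.
\item Let $y$ be $A$-regular, and let $f=f_0+tf_1$, where the vectors
  $f_0,f_1$ do not depend on $Z_y$. Outside an event of probability
  $2A\epsilon$,
  \[
    |t|\,\|f_0\|\le\epsilon^{-1}\|f\|,\qquad
    |t|^2\|f_1\|\le(\epsilon^{-1}+|t|)\,\|f\| .
  \]
\item Add a common real number $v$ to the potential on a set $\cM$ of $n$
  sites. Then $\|G_\cM\|\le3n/\epsilon$ for all $v$ outside a set of measure
  $2n\epsilon$.
\item Let $m_n=\max_{|x|_\infty=n}|g(x)|$. If $(H_0+Z-z)g=0$ on
  $\{|x|_\infty=n+1\}$, and $Z-z$ is bounded by a constant, then
  $m_n\le C(m_{n+1}+m_{n+2})$. This also holds for $\eta=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) follows from \eqref{schur} and \eqref{offdiag}.

For (ii), $\|f\|^2/|t|^2=\|(Z_y-\xi_y)f_0+f_1\|^2$ is a nonnegative quadratic
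polynomial in the real variable $Z_y$, with leading coefficient $\|f_0\|^2$.
It is therefore at least $\|f_0\|^2(Z_y-v_0)^2$ for some real $v_0$. This
gives the first inequality when $|Z_y-v_0|\ge\epsilon$. The second follows
from $tf_1=f-f_0$. For $f=G_{xx'}$, note that $f_0=G^{(y)}_{xx'}$ and
$t^2f_1=G_{xy}G_{yx'}$.

In (iii), $G_\cM=(v+A_0)^{-1}$ with $A_0$ independent of $v$. Let $\lambda_j$
be the eigenvalues of $A_0$, and bring $G_\cM$ to triangular form by a
unitary. Since $\Im G_\cM\ge0$, the strictly triangular part has
Hilbert--Schmidt norm at most $\sqrt2\tr\Im G_\cM$. Hence
$\|G_\cM\|\le3\sum_j|v+\lambda_j|^{-1}$, and (iii) follows.

For (iv), suppose for instance that $x_1=|x|_\infty=n$. The equation at
$x+e_1$ expresses $g(x)$ through values at sites of norm $n+1$ or $n+2$.
\end{proof}

\section{The spectral edges and dimension one}\label{appE}

Suppose that $d=1$ or $\dist(E_0,\supp\rho)\ge2d$. We claim that there is an
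open interval $I\ni E_0$ such that
\begin{equation}\label{DL}
  \EE\sup_{|f|\le1}|\langle\delta_x,(f\chi_I)(H)\delta_0\rangle|
  \le C\e^{-c|x|}.
\end{equation}
For $d=1$ this is the theorem of Kunz and Souillard \cite{KS}. In any
dimension, the finite-volume criteria of \cite{ASFH} give \eqref{DL} provided
that
\begin{equation}\label{initial}
  \PP\bigl(\dist(E_0,\sigma(H_\Lambda))\le n^{-1/2}\bigr)=O(n^{-m})
  \quad\text{for every $m$},
\end{equation}
where $H_\Lambda$ is the restriction of $H$ to a cube of side $n$.

To verify \eqref{initial} we argue as in \cite{Si87}. The potential
$V'=|V-E_0|-2d$ is i.i.d., bounded, nonnegative, and not identically zero. If
$(H_\Lambda-E_0)\phi=\epsilon\phi$, then
$(2d-H_0+V')|\phi|\le|\epsilon|\,|\phi|$ pointwise. Hence
\[
  \dist(E_0,\sigma(H_\Lambda))\ge\inf\sigma\bigl((2d-H_0+V')_\Lambda\bigr).
\]
The Lifshitz tail estimate \cite{Ki} says that the right side is at most
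$n^{-1/2}$ with a probability that decays faster than any power of $n$. This
is \eqref{initial}.

Now choose $g\in C_c^\infty(I)$ with $0\le g\le1$ and $g=1$ near $E_0$. Split
the function $\eta(\lambda-E-\ii\eta)^{-1}$ into its products with
$g(\lambda)$ and with $1-g(\lambda)$. The first product is bounded by one and
supported in $I$, so \eqref{DL} bounds its contribution to $\cD$. For $E$
near $E_0$ and $\eta\le1$, the second product agrees on $\mathfrak S$ with a
function $f$ that stays in a bounded subset of $C_c^\infty(\RR)$. Thus
$\|X_kf(H)\delta_0\|\le C\int|t|\,|\widehat f(t)|\,\dd t\le C$. So
$\cD(E,\eta)$ is bounded for these $E$ and $\eta$.

\end{document}
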